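# Domination and colouring without long induced paths: polynomial algorithms for every path length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Camby and Schaudt proved a domination theorem for $P_k$-free graphs. They used it to decide 2-colourability of hypergraphs with $P_7$-free incidence graph in polynomial time, and asked what happens for larger $k$. We prove a decomposition theorem that gives a polynomial algorithm for every fixed $k$, even with lists and any number of colours. The same theorem shows that 3-colouring $P_k$-free graphs is polynomial for every fixed $k$. We also reduce the running time of their domination algorithm from $O(n^5(n+m))$ to $O(k^2(n+m))$, with a stronger guarantee on its output.

## 1. Introduction

A graph is *$P_k$-free* if it has no induced path on $k$ vertices. Throughout, $k\ge4$. A colouring of a hypergraph is *proper* if every hyperedge contains two vertices of different colours.

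### Previous results

Camby and Schaudt [5] proved that every connected $P_k$-free graph has a connected dominating set inducing either a $P_{k-2}$-free graph or $P_{k-2}$. They compute such a set in time $O(n^5(n+m))$, where $n$ and $m$ count vertices and edges. General existence theorems for dominating subgraphs are due to Bacsó [2] and Tuza [17].

Camby and Schaudt deduced that Hypergraph 2-Colourability is polynomial when the incidence graph is $P_7$-free, extending the $P_6$-free case [11]. They left $k=8$ open and asked whether there is any $k$ for which the problem is not polynomial. I know of no later polynomial algorithm for any $k\ge8$, and of no faster algorithm for their domination theorem.

For two related problems on $P_k$-free graphs, the best known results are these.

- List 3-Colouring is polynomial for $k\le7$ [4] and quasi-polynomial for every fixed $k$ [13]. The 2026 papers [15, 16] report these as the state of the art. Polynomial solvability for $k\ge8$ was open even without lists.
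- Maximum Weight Independent Set is polynomial for $k\le6$ [8], and for $k=7$ with bounded clique number [6]. It is quasi-polynomial for every fixed $k$ [7, 13].

### New results

**Theorem A.** *For every fixed $k$, the following problems can be solved in polynomial time, and a solution can be found if one exists.*

1. *Proper list colouring of hypergraphs with $P_k$-free incidence graph. The lists are arbitrary and part of the input, so this includes Hypergraph 2-Colourability.*
2. *List 3-Colouring of $P_k$-free graphs.*
3. *Maximum Weight Independent Set in $P_k$-free graphs whose clique number is bounded by a fixed constant.*

Part 1 answers the question of Camby and Schaudt for all $k$. The exponents we obtain are very large. In part 2, some dependence of the exponent on $k$ is unavoidable unless $\mathrm{FPT}=\mathrm{W}[1]$ [15].

Theorem A follows from a structure theorem, which needs some definitions. Let $\mathcal Z$ be a family of subsets of $V(G)$. We identify components with their vertex sets.

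- $\mathcal Z$ has *growth $d$* if $|\{Z\cap S:Z\in\mathcal Z\}|\le(|S|+1)^d$ for all $S\subseteq V(G)$.
- A *$c$-union* of $\mathcal Z$ is a union of at most $c$ members. The empty set is allowed.
- A *$c$-piece* is a component of $G-X$ for some $c$-union $X$.
- Given $d$, a vertex set is *scattered* if every member of $\mathcal Z$ contains at most $d$ of its vertices.
- $\mathcal Z$ is a *$(d,b)$-system* if it covers $V(G)$, has growth $d$, and no two disjoint scattered sets of size $b$ are complete to each other.

**Theorem B.** *For all $k,h,d,b$ there is $M$ with the following property. Let $G$ be $P_k$-free with $\chi(G)\le h$, and let $\mathcal Z$ be a $(d,b)$-system in $G$. Then there is a sequence $K_1,\dots,K_T$ of distinct $M$-pieces such that:*

1. *every component of $G$ occurs in the sequence;*
2. *for each $i$ there is an $M$-union $Y_i$ such that every component of $G[K_i\setminus Y_i]$ is contained in some $K_j$ with $j<i$.*

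The piece $K_j$ need not be contained in $K_i$. Our proof relies on this freedom.

Finally, we improve the domination algorithm of [5]. A *private neighbour* of $x\in X$ is a vertex outside $X$ whose only neighbour in $X$ is $x$.

**Theorem C.** *Let $G$ be connected, and let $k\ge4$ be least such that $G$ is $P_k$-free. Without knowing $k$, one can find in time $O(k^2(n+m))$ a connected dominating set $X$ satisfying one of the following.*

- *(a) $G[X]$ is a path on at most $k-2$ vertices.*
- *(b) Each non-cut vertex $x$ of $G[X]$ has a private neighbour $y_x$ such that these neighbours are pairwise nonadjacent.*

*In case (b), $G[X]$ is $P_{k-2}$-free.*

The existence statement in Theorem C is essentially Tuza's leaf-graph theorem [17]. The new part is the algorithm, which takes linear time for each fixed $k$ and $O(n^2(n+m))$ time in general.

### Ideas from earlier work

We use Gyárfás's path argument [9], in its separator form [3], and Matoušek's $(p,q)$-theorem [12]. VC-dimension arguments for $P_k$-free graphs of bounded clique number appear in [6]. Alternately enlarging and splitting a boundary comes from treewidth theory [14]. Dynamic programming over sets that need only suit one unknown solution is in the spirit of the container method [1]. For related structure when a biclique is excluded, see [10].

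## 2. Preliminaries

We write $N[S]$ for the closed neighbourhood of $S$ and $\Gamma(S)=\bigcap_{v\in S}N(v)$ for its common neighbourhood. We abbreviate $\Gamma(\{u,v\})$ to $\Gamma(u,v)$. Connected sets are nonempty.

The family of sets of size at most one has growth 1. If two families have growth $d_1,d_2\ge1$, then their union has growth $d_1+d_2$. So do the families of their pairwise unions and of their pairwise intersections.

Gyárfás [9] proved that $P_k$-free graphs satisfy $\chi\le(k-1)^{\omega-1}$. We need two further known facts.

**Fact 1** [3, 9]. *For every graph $H$ and $W\subseteq V(H)$, there is a possibly empty induced path $L$ such that each component of $H-N_H[L]$ contains at most $|W|/2$ vertices of $W$.*

*Proof.* Call a component large if it contains more than half of $W$. If $H$ has none, take $L$ empty. Otherwise choose $v_1$ in the large component $C_0$. While $H-N[\{v_1,\dots,v_i\}]$ has a large component $C_i$, we have $C_i\subsetneq C_{i-1}$. Choose $v_{i+1}\in C_{i-1}\setminus C_i$ with a neighbour in $C_i$. It is adjacent to $v_i$ and to no earlier vertex. The process ends with the required path. ∎

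**Fact 2** (Matoušek [12]). *For all $d,\ell,p$ there is $t$ with the following property. Let $\mathcal F$ be a family of growth $d$ covering a finite set $V$. Let $\mathcal Q$ be a family of nonempty subsets of $V$ of size at most $\ell$. Then either*

- *some $t$-union of $\mathcal F$ meets every member of $\mathcal Q$, or*
- *there are $Q_1,\dots,Q_p\in\mathcal Q$ such that each member of $\mathcal F$ meets at most $d$ of them.*

Matoušek's theorem concerns finite families of nonempty sets whose dual shatter function is bounded by a given function $f(x)=o(x^{d+1})$. It says that if some $d+1$ among every $p\ge d+1$ of the sets have a common point, then the family has a transversal of size bounded in terms of $f,d,p$. To obtain Fact 2, assume $p\ge d+1$ and apply it to the nonempty sets $\{F\in\mathcal F:F\cap Q\ne\emptyset\}$ for $Q\in\mathcal Q$. Any $x$ of these determine at most $(\ell x+1)^d$ Venn cells.

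**Lemma 1.** *Let $G$ be $P_k$-free, let $A$ be independent, and let $r\ge1$. Let $R_1,\dots,R_k\subseteq V(G)\setminus A$ be sets, not necessarily distinct, such that:*

- *no edge joins $R_i$ to $R_j$ when $i\ne j$;*
- *each vertex of each $R_j$ has at most $r$ neighbours in $A$;*
- *for each $j$, any two vertices of $A$ are joined by a path with interior in $R_j$.*

*Then $|A|<2k^3r$.*

*Proof.* Suppose $|A|\ge2k^3r$. For each $j$ and each pair in $A$, fix a shortest path joining the pair with interior in $R_j$. It is induced, so it has fewer than $k$ vertices.

Choose distinct $a_0,\dots,a_k\in A$ uniformly at random. Let $L_j$ be the fixed path from $a_{j-1}$ to $a_j$ through $R_j$. Given $a_{j-1}$ and $a_j$, any other $a_i$ has a neighbour in the interior of $L_j$ with probability at most $kr/(|A|-2)$. There are fewer than $k^2$ such events, so for some choice none occurs.

For this choice the interiors are disjoint. Indeed, a vertex interior to both $L_i$ and $L_j$ lies in $R_j$ and so has no neighbour in $R_i$. It is therefore adjacent to both ends of $L_i$. One of these is not an end of $L_j$, contrary to our choice.

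Thus $L_1\cup\dots\cup L_k$ is an induced path on more than $k$ vertices, a contradiction. ∎

**Lemma 2.** *There is $d_0=d_0(k,h)$ such that the open neighbourhoods of any $P_k$-free graph with $\chi\le h$ form a family of growth $d_0$.*

*Proof.* By the Sauer–Shelah lemma, it suffices to bound the size of a set shattered by neighbourhoods. Fix a proper $h$-colouring. A large shattered set has a large independent subset $A$. For each pair $\{u,v\}\subseteq A$, choose a vertex $x_{uv}$ with $N(x_{uv})\cap A=\{u,v\}$, and give the pair the colour of $x_{uv}$.

If $A$ is large enough, Ramsey's theorem gives $a_1,\dots,a_k\in A$ all of whose pairs have the same colour. Then $a_1,x_{a_1a_2},a_2,x_{a_2a_3},\dots,a_k$ is an induced path, a contradiction. ∎

## 3. Proof of Theorem B

Fix $G$ and $\mathcal Z$ as in the theorem. Constants depend only on $k,h,d,b$, unless other parameters are named. Unions are unions of $\mathcal Z$ unless another family is named.

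The proof uses two kinds of separator. Progress is measured with *guards*, which are sets of the form $\{v\}$ or $N[v]$. Each guard is kept away from the current piece by its own bounded union of $\mathcal Z$. When a guard becomes redundant, we discard its union too. The piece may then grow, but the region enclosed by the guards does not.

### Breaking a set

A set $X$ *breaks* $A$ if, for each component $K$ of $G-X$, some $v\in A$ satisfies $N[v]\cap K=\emptyset$. This property is preserved when $X$ or $A$ is enlarged.

**Lemma 3.** *For all $r,s\ge1$ there is $c(r,s)$ such that every set $A$ with $|A|\ge2hk^3r$ satisfies one of the following:*

1. *a $c(r,s)$-union breaks $A$;*
2. *$|A\cap\Gamma(B)|>r$ for some scattered set $B$ of size $s$.*

*Proof.* By passing to a subset, assume that $A$ is independent and has size $a=2k^3r$. Put $\ell=ak$. Let $\mathcal Q$ consist of the connected subsets of $V(G)\setminus A$ that have size at most $\ell$ and contain a neighbour of every vertex of $A$. Apply Fact 2 to $\mathcal Z$ and $\mathcal Q$, with $p$ sufficiently large in terms of $k,d,b,r,s$.

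Suppose a $t$-union meets every member of $\mathcal Q$. Add at most $a$ members of $\mathcal Z$ to cover $A$, and call the resulting union $X$. If $X$ does not break $A$, some component of $G-X$ contains a neighbour of each vertex of $A$. Join one of these neighbours to the others by shortest paths in that component. This gives a member of $\mathcal Q$ disjoint from $X$, a contradiction. So outcome 1 holds with $c(r,s)=t+a$.

Otherwise we obtain $Q_1,\dots,Q_p\in\mathcal Q$ such that each member of $\mathcal Z$ meets at most $d$ of them. Since $\mathcal Z$ covers $V(G)$, each vertex lies in at most $d$ of them. We can therefore keep at least $p/(\ell d)$ of them that are pairwise disjoint. Any set formed by choosing at most one vertex from each of these is scattered.

Suppose that at least $s\binom a{r+1}$ of the kept sets contain a vertex with more than $r$ neighbours in $A$. By pigeonhole, $s$ such vertices, from different sets, have $r+1$ common neighbours in $A$. This is outcome 2.

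Otherwise discard all sets containing such a vertex, and number the vertices within each remaining set. Colour a pair $i<j$ with $0$ if there is no edge between $Q_i$ and $Q_j$. If there is an edge, colour the pair with some $(x,y)$ such that vertex $x$ of $Q_i$ is adjacent to vertex $y$ of $Q_j$. For $p$ large enough, Ramsey's theorem gives $\max(k,2b)$ sets all of whose pairs have one colour.

Colour $0$ contradicts Lemma 1. For colour $(x,y)$, take vertex $x$ from each of the first $b$ sets and vertex $y$ from each of the next $b$. These form two scattered sets complete to each other, which is also a contradiction. ∎

Put $s_0=2hk^3b$. When $r=s=b$ and $A$ is scattered, outcome 2 is impossible. So there is a constant $c_1\ge1$ with the following property.

**(I)** *Every scattered set of size $s_0$ is broken by a $c_1$-union.*

Let $\mathcal V$ consist of all singletons and all sets $\Gamma(B)$ with $B$ scattered of size $s_0$. By Lemma 2, $\mathcal V$ has growth $d_1=s_0d_0+1$.

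**(II)** *For each $F\in\mathcal V$ there is a $c_1$-union $X_F$ such that every component of $G-X_F$ is disjoint from some guard containing $F$.*

For $F=\{v\}$, take a member of $\mathcal Z$ containing $v$. For $F=\Gamma(B)$, break $B$ using (I), and note that $F\subseteq N[v]$ for every $v\in B$.

Finally, Lemma 3 with $r=d_1$ and $s=s_0$ gives a constant $c_2$ with the following property.

**(III)** *If $|A|\ge2hk^3d_1$ and every member of $\mathcal V$ contains at most $d_1$ vertices of $A$, then a $c_2$-union breaks $A$.*

### Obtaining new guards

**Lemma 4.** *There are constants $g,c\ge1$ with the following property. Suppose that for every $Y\subseteq V(G)$ we are given a set $P(Y)\subseteq V(G)\setminus Y$ of size at most $k$. Then there is a $c$-union $X$ such that, for each component $K$ of $G-X$, some set of the form $Y\cup N[P(Y)]$ is covered by at most $g$ guards disjoint from $K$.*

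*Proof.* Put $p=2hk^3d_1^2$, and take $t$ from Fact 2 with parameters $d_1,k,p$. Set
$$g=t+k,\qquad c=ptc_1+k^pc_2.$$
For each $t$-union $Y$ of $\mathcal V$, fix a representation as a union of at most $t$ members $F$, and let $X_Y$ be the union of the corresponding sets $X_F$. By (II), for each component of $G-X_Y$, the set $Y$ is covered by at most $t$ guards disjoint from that component. If $P(Y)=\emptyset$ for one such $Y$, take $X=X_Y$.

Otherwise apply Fact 2 to $\mathcal V$ and the family
$$\{P(Y):Y\text{ is a }t\text{-union of }\mathcal V\}.$$
The first alternative is impossible, because $Y$ misses $P(Y)$. So there are $t$-unions $Y_1,\dots,Y_p$ of $\mathcal V$ such that each member of $\mathcal V$ meets at most $d_1$ of the sets $P(Y_i)$.

Consider any choice of vertices $v_i\in P(Y_i)$, and put $A=\{v_1,\dots,v_p\}$. Since $\mathcal V$ contains the singletons, $|A|\ge p/d_1=2hk^3d_1$. Each member of $\mathcal V$ contains at most $d_1$ vertices of $A$. By (III), a $c_2$-union breaks $A$.

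Let $X$ be the union of $X_{Y_1},\dots,X_{Y_p}$ and one such breaking set for each of the at most $k^p$ choices. Let $K$ be a component of $G-X$. If $K$ met $N[P(Y_i)]$ for every $i$, we could choose each $v_i\in P(Y_i)$ with $N[v_i]\cap K\ne\emptyset$. But $X$ breaks the resulting set $A$. Hence $K$ misses $N[P(Y_i)]$ for some $i$. Use the guards $N[v]$ for $v\in P(Y_i)$, together with the at most $t$ guards that cover $Y_i$ and miss $K$. ∎

### Discarding old guards

Fix $g$ and $c$ from Lemma 4. A guard $D$ is *cut off* from a connected set $K$ if there is a $c$-union $X$, disjoint from $K$, such that the component of $G-X$ containing $K$ misses $D$. In that case $D$ is also cut off from every connected subset of $K$.

If a connected set $K$ misses all members of a family $\mathcal D$ of guards, let $U(\mathcal D,K)$ be the component of $G-\bigcup\mathcal D$ containing $K$.

**Lemma 5.** *There is a constant $q$ such that, for each family $\mathcal D$ of $q$ guards, some $c$-union $X$ has the following property. For every connected set $K$ disjoint from $X\cup\bigcup\mathcal D$, there is a family $\mathcal D'$ of fewer than $q$ guards such that:*

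- *each member of $\mathcal D'$ belongs to $\mathcal D$ or is cut off from $K$;*
- *$U(\mathcal D',K)\subseteq U(\mathcal D,K)$.*

*Proof.* Choose an integer $w\ge4k$ so large that
$$g+e<w/4,\qquad\text{where } e=k+1+4kd_0\ln(w+1).$$
Put $q=(h+1)w$. By pigeonhole, there is a set $W$ of $w$ vertices such that one of two cases holds:

1. $\{v\}\in\mathcal D$ for all $v\in W$;
2. $W$ is independent and $N[v]\in\mathcal D$ for all $v\in W$.

**Claim.** *For every $Y\subseteq V(G)$, there are $P(Y)\subseteq V(G)\setminus Y$ of size at most $k$ and $\mathcal E(Y)\subseteq\mathcal D$ of size at most $e$ such that every connected set avoiding*
$$Y\cup N[P(Y)]\cup\bigcup\mathcal E(Y)\tag{$*$}$$
*misses at least $w/4$ members of $\mathcal D$.*

In case 1, apply Fact 1 to $G-Y$ and $W\setminus Y$. Let $P(Y)$ be the vertex set of the resulting path, and let $\mathcal E(Y)$ be empty.

In case 2, call a vertex *heavy* if it has at least $w/(4k)$ neighbours in $W$. Heavy vertices have at most $(w+1)^{d_0}$ distinct neighbourhoods in $W$. For any collection of these neighbourhoods, some vertex of $W$ lies in at least a $1/(4k)$ fraction of them. Greedy selection therefore gives $W_0\subseteq W$, of size at most $1+4kd_0\ln(w+1)$, containing a neighbour of every heavy vertex.

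Let $H$ be the subgraph induced by
$$W\cup\bigl(V(G)\setminus(Y\cup N[W_0])\bigr).$$
Every $v\in V(H)$ satisfies $|N[v]\cap W|\le w/(4k)$. For $v\notin W$ this holds because $v$ is not heavy. For $v\in W$ it holds because $W$ is independent and $w\ge4k$.

Apply Fact 1 to $H$ and $W$, and let $L$ be the vertex set of the path. Then $|L|<k$, so $|N[L]\cap W|\le w/4$. Put
$$P(Y)=L\setminus W,\qquad \mathcal E(Y)=\{N[v]:v\in W_0\cup(L\cap W)\}.$$
A connected set $S$ avoiding $(*)$ lies in one component $C$ of $H-N[L]$. If $v\in W$ and $N[v]$ meets $S$, then $v\in N[L]$ or $v\in C$. There are at most $w/4+w/2$ such vertices. This proves the claim.

Apply Lemma 4 to the function $P$, obtaining $X$. Given $K$, consider the component of $G-X$ containing it. Lemma 4 supplies a set $Y$ and a family $\mathcal N$ of at most $g$ guards that cover $Y\cup N[P(Y)]$ and are cut off from $K$. Define
$$S=U(\mathcal N\cup\mathcal E(Y),K),\qquad 
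\mathcal D'=\mathcal N\cup\mathcal E(Y)\cup\{D\in\mathcal D:D\cap S\ne\emptyset\}.$$
By the claim, $|\mathcal D'|\le g+e+q-w/4<q$.

The connected set $U(\mathcal D',K)$ lies in $S$, so it misses every member of $\mathcal D$ that misses $S$. It misses the other members of $\mathcal D$ because they belong to $\mathcal D'$. Hence it lies in $U(\mathcal D,K)$. ∎

### Ordering the pieces

*Proof of Theorem B.* Put $M=qc$. A *position* is a pair $(\mathcal D,K)$, where $K$ is connected and $\mathcal D$ is a family of at most $q$ guards, all cut off from $K$. Its *rank* is the pair $(|U(\mathcal D,K)|,|\mathcal D|)$. Ranks are ordered lexicographically.

Every position $(\mathcal D,K)$ can be enlarged to a position $(\mathcal D,\widehat K)$ of the same rank in which $\widehat K\supseteq K$ is an $M$-piece. To see this, choose for each $D\in\mathcal D$ a $c$-union witnessing that $D$ is cut off from $K$. Delete all these unions from $G$, and let $\widehat K$ be the component containing $K$. The same witnesses work for $\widehat K$, and $U(\mathcal D,\widehat K)=U(\mathcal D,K)$.

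List all $M$-pieces that occur in positions, in nondecreasing order of the least rank with which they occur. Each component of $G$ is listed, since we may take $\mathcal D=\emptyset$.

Let $K$ be a listed piece, and let $(\mathcal D,K)$ attain its least rank. It suffices to find a $c$-union $X$ such that every component $K'$ of $G[K\setminus X]$ occurs in a position of smaller rank. Enlarging that position then places $K'$ inside an earlier piece.

If $|\mathcal D|<q$, choose $v\in K$ and a member $X\in\mathcal Z$ containing $v$. Then $(\mathcal D\cup\{\{v\}\},K')$ is a position. Its set $U$ lies in $U(\mathcal D,K)\setminus\{v\}$, so its rank is smaller.

If $|\mathcal D|=q$, take $X$ from Lemma 5. For each $K'$, the lemma gives a position $(\mathcal D',K')$ with fewer guards and with $U(\mathcal D',K')\subseteq U(\mathcal D,K)$. Again its rank is smaller. ∎

## 4. Proof of Theorem A

We treat the three problems together. Let $G$ be the input graph, or the incidence graph in problem 1, and let $n=|V(G)|$.

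A solution is a labelling of vertices. In problems 1 and 2 the labels are colours. In problem 3 the labels are $0$ and $1$, where $1$ means selected. In problem 1, a labelling of a subset of $V(G)$ labels only the hypergraph vertices in that subset.

Number the labels $0,\dots,\lambda-1$. Giving label $a$ to the $i$th vertex has *cost* $a\lambda^{i-1}$. In problem 3, scale the weights to integers $w_i$ and use the cost $a(2^{i-1}-2^nw_i)$ instead. The cost of a labelling is the sum over its vertices. Costs have polynomial bit length, and distinct labellings of the same set have distinct costs. In problem 3, the cheapest solution has maximum weight.

For the analysis, assume that a solution exists, and let $\sigma$ be the cheapest one. Then $\chi(G)\le h$ for a constant $h$. We take $h=2$ in problem 1, $h=3$ in problem 2, and Gyárfás's bound in problem 3.

### Certificates

A *certificate* is a subset of $V(G)$ with a labelling of one of the following forms.

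- In problems 2 and 3: a singleton or a set $\Gamma(u,v)$, with a constant label. We allow $u=v$.
- In problem 1: a single hypergraph vertex or the intersection of two hyperedges, with a constant label.
- Also in problem 1: a set $\{u,v\}\cup\Gamma(u,v)$, where $u,v$ are hypergraph vertices that receive different labels.

The list $\mathcal C$ of all certificates can be computed in polynomial time. Call a certificate *true* if its labels agree with $\sigma$. Let $\mathcal Z$ be the family of underlying sets of true certificates. The algorithm will not need to know $\mathcal Z$.

**Lemma 6.** *$\mathcal Z$ is a $(d,b)$-system for some $d,b$ depending only on $k,h$.*

*Proof.* Singletons cover the vertices. In problem 1, each hyperedge is also covered, because it contains two vertices with different $\sigma$-labels. Lemma 2 shows that $\mathcal Z$ has growth $d=2d_0+3$.

Put $a=2k^3d$. Lemma 1, with all $R_j$ equal, gives the following.

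**(†)** *Let $B,R$ be disjoint independent sets with $|B|\ge a$. Then either some $u\in R$ has more than $d$ neighbours in $B$, or some two vertices $x,y\in B$ have no common neighbour in $R$.*

Put $b=ha$, and let $A,B$ be disjoint sets of size $b$ that are complete to each other. We show that one of them is not scattered.

*Problem 1.* We may assume that $A$ consists of vertices and $B$ of hyperedges. Fix $v\in A$. Let $R$ be the set of hypergraph vertices whose label differs from $\sigma(v)$, and apply (†). In the first case, $\{u,v\}\cup\Gamma(u,v)$ belongs to $\mathcal Z$ and contains more than $d$ members of $B$. In the second case, the intersection of the hyperedges $x,y$ is monochromatic. It therefore belongs to $\mathcal Z$, and it contains $A$.

*Problem 2.* Pass to monochromatic subsets of size $a$, say with $A$ red and $B$ blue. Let $R$ be the green class, fix $v\in A$, and apply (†). In the first case, $\Gamma(u,v)$ is entirely blue and contains more than $d$ vertices of $B$. In the second case, $\Gamma(x,y)$ is entirely red and contains $A$.

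*Problem 3.* Pass to independent subsets of size $a$. Let $R=\sigma^{-1}(1)$. One of $A,B$ misses $R$, say $B$. Apply (†). In the first case, $N(u)=\Gamma(u,u)$ has constant label $0$ and contains more than $d$ vertices of $B$. In the second case, $\Gamma(x,y)$ has constant label $0$ and contains $A$. ∎

Take $M$ and $K_1,\dots,K_T$ from Theorem B. The pieces are distinct, so
$$T\le T_0:=n(|\mathcal C|+1)^M.$$

### Local optimality

A *guess* $\gamma$ is a set of at most $2M$ certificates whose labels agree on overlaps. Let $X_\gamma$ be the union of their sets, and let $\varphi_\gamma$ be the combined labelling. A guess is *true* if all its certificates are true.

Let $K$ be a component of $G-X_\gamma$. A labelling of $K$ is *$\gamma$-feasible* if it respects any lists on $K$ and, together with $\varphi_\gamma$, satisfies the following constraints:

- in problem 1, those of all hyperedges that belong to $K$ as nodes of $G$;
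- in problems 2 and 3, those of all edges with an end in $K$.

These constraints involve only $K\cup X_\gamma$, so feasibility can be tested in polynomial time.

**Lemma 7.** *If $\gamma$ is true, then $\sigma|_K$ is the unique cheapest $\gamma$-feasible labelling of $K$.*

*Proof.* It is clearly feasible. Replacing it in $\sigma$ by any other $\gamma$-feasible labelling gives another solution. This is immediate in problems 2 and 3. In problem 1, the only further hyperedges that can be affected are those in $X_\gamma$. By the definition of certificates, each of these contains two differently labelled vertices of $X_\gamma$, and their labels are unchanged. The lemma follows from the choice of $\sigma$. ∎

### The algorithm

Maintain a pool of labelled subsets of $V(G)$, initially empty. Perform $T_0$ rounds. In each round, do the following for every pair of guesses $\gamma\subseteq\gamma'$ and every component $K$ of $G-X_\gamma$.

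1. Label $K\cap X_{\gamma'}$ according to $\varphi_{\gamma'}$.
2. Each component $K'$ of $G[K\setminus X_{\gamma'}]$ is also a component of $G-X_{\gamma'}$. Consider the restrictions to $K'$ of all pool members whose sets contain $K'$. Choose the cheapest $\gamma'$-feasible restriction, if there is one.
3. If step 2 succeeds for every $K'$, add $K$ with the combined labelling to the pool.

At the end, choose for each component of $G$ its cheapest $\emptyset$-feasible labelling in the pool, and output their union. If some component has none, report that there is no solution.

There are polynomially many guesses and rounds, and each round adds polynomially many pool members. The running time is therefore polynomial. Any labelling that is output is a solution.

Suppose a solution exists. We show by induction that the pool contains $\sigma|_{K_i}$ after round $i$. Choose a true guess $\gamma$ of size at most $M$ such that $K_i$ is a component of $G-X_\gamma$. Obtain $\gamma'$ by adding at most $M$ true certificates whose sets have union $Y_i$.

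Every component $K'$ considered in step 2 lies in some $K_j$ with $j<i$. By induction, $\sigma|_{K'}$ is available as a restriction of a pool member. By Lemma 7, it is the restriction chosen. Step 3 therefore adds $\sigma|_{K_i}$.

Every component of $G$ is some $K_i$, so the algorithm outputs $\sigma$. This proves Theorem A. ∎

## 5. Proof of Theorem C

### Layerings

Choose a root $r$. Put $X_0=S_{-1}=\{r\}$, and write $S_i=N[X_0\cup\dots\cup X_i]$ for $i\ge0$. While $S_i\ne V(G)$, choose an inclusion-minimal set
$$X_{i+1}\subseteq S_i\setminus S_{i-1}$$
that has a neighbour in every component of $G-S_i$.

Such a set exists. Let $C$ be a component of $G-S_i$, and let $C'$ be the component of $G-S_{i-1}$ containing it. Since $X_i$ has a neighbour in $C'$, we have $C\ne C'$. Some vertex of $C'\setminus C$ therefore has a neighbour in $C$, and this vertex lies in $S_i\setminus S_{i-1}$.

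Call the resulting sequence $X_0,\dots,X_j$ a *layering*, and let $X$ be its union. Each vertex of $X_{i+1}$ has a neighbour in $X_i$ and none in an earlier layer. So $X$ is a connected dominating set, and there are fewer than $k$ layers.

Each layer takes $O(n+m)$ time. Compute the components and count the candidate vertices adjacent to each. Then scan the candidates, deleting one whenever all counts would stay positive.

By minimality, each $x\in X_{i+1}$ is the only vertex of its layer with a neighbour in some component $C_x$ of $G-S_i$. Earlier layers have no neighbours in $C_x$, and later layers lie outside $S_i$. Hence:

**(‡)** *$x$ is the only vertex of $X\setminus C_x$ with a neighbour in $C_x$.*

If $C_x$ meets $X$, then $x$ is a cut vertex of $G[X]$, separating $C_x\cap X$ from $r$. Otherwise call $x$ *terminal*, and choose $y_x\in C_x$. Since $X$ is dominating, (‡) shows that $y_x$ is a private neighbour of $x$.

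These private neighbours are pairwise nonadjacent. Let $x\in X_{i+1}$ be terminal, and let $x'\ne x$ be terminal and in the same or a later layer. Then $y_{x'}\notin S_i$. If $y_{x'}$ were adjacent to $y_x$, it would lie in $C_x$, contradicting (‡).

### The root

If every layer is a singleton, $G[X]$ is a path. Delete end vertices for as long as the set remains dominating. Either one vertex remains, or an end has a private neighbour, which extends the induced path. In both cases (a) holds.

Otherwise let $\{p_0\},\dots,\{p_\ell\}$ be the maximal initial sequence of singleton layers, with $p_0=r$. There are three cases.

*Case 1: $r$ is a cut vertex of $G[X]$.* Every non-cut vertex is terminal, so $X$ satisfies (b).

*Case 2: $r$ is not a cut vertex and has no private neighbour.* Then $X\setminus\{r\}$ is a connected dominating set. A nonterminal vertex $x\ne r$ remains a cut vertex unless $X_1=\{x\}$, because it separates $C_x\cap X$ from $X_1\setminus\{x\}$. If $X_1=\{x\}$, put $y_x=r$. This is a private neighbour of $x$, and all the other chosen neighbours lie outside $N[r]$. Thus $X\setminus\{r\}$ satisfies (b).

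*Case 3: $r$ is not a cut vertex and has a private neighbour $y$.* Restart with root $y$ and initial layers $\{y\},\{p_0\},\dots,\{p_\ell\}$.

These layers are valid. Their vertices form an induced path. For $0\le i\le\ell$, the graph $G-N[\{y,p_0,\dots,p_{i-1}\}]$ contains the nonempty set $R=X_{i+1}\cup\dots\cup X_j$. All its vertices are dominated by the connected set $R\cup\{p_i\}$. Thus $p_i$ has a neighbour in each of its components, as required.

Each restart increases the number of initial singleton layers, so there are fewer than $k$ restarts. The total time is $O(k^2(n+m))$.

### Induced paths in case (b)

Let $X$ satisfy (b), and suppose $G[X]$ contains an induced path $L$ on $k-2\ge2$ vertices. Extend $L$ at each end $x$ as follows. If $x$ is not a cut vertex of $G[X]$, add $y_x$. Otherwise add a neighbour of $x$ in a component of $G[X]-x$ that does not contain $L-x$.

Each added vertex has exactly one neighbour on $L$, so the two added vertices are distinct. They are also nonadjacent:

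- If both are private neighbours, this follows from (b).
- If exactly one is a private neighbour, it follows from privacy.
- If neither is, they lie in different components of $G[X]-x$, for either end $x$.

We obtain an induced $P_k$ in $G$, a contradiction. This proves Theorem C. ∎
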